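# Saturation of Kostka Polynomials and Ground State Energies

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove A. N. Kirillov's generalized saturation conjecture: when the partitions $\lambda$ and $\mu$ are multiplied by $N$, so is the lowest degree of their parabolic Kostka polynomial. We also prove the analogue of Fulton's conjecture for the lowest coefficient. As applications we obtain scaling laws for the ground states of solvable lattice models and for the branching functions of $\widehat{sl}_r/sl_r$.

## 1. Introduction

The Kostka polynomial $K_{\lambda\mu}(q)$ counts semistandard tableaux by charge [LS]. Nakayashiki and Yamada [NY] showed that the charge is the energy of a path in a solvable lattice model, and that this energy counts lines winding around a periodic diagram. The highest energy is $\sum_i i(\mu_i-\lambda_i)$ [M]. The lowest one, the ground state energy, is much harder to describe.

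The parabolic Kostka polynomials $K_{\lambda\mu\eta}(q)$ of [SW, Kir] depend also on a composition $\eta$, and reduce to $K_{\lambda\mu}(q)$ for $\eta=(1^n)$. Fix $\eta$ and write a nonzero such polynomial as
$$K_{\lambda\mu\eta}(q)=b(\lambda,\mu)\,q^{a(\lambda,\mu)}+\text{higher terms},\qquad b(\lambda,\mu)\neq0 .$$
In 2004 Kirillov [Kir] conjectured that $a$ is a homogeneous piecewise linear function of the partitions $\lambda,\mu$. This is the *generalized saturation conjecture*. He also proposed an analogue of Fulton's conjecture for $b$. Our main theorem (Theorem 4.1) has the following consequence.

**Theorem 1.1.** *Let $\lambda,\mu$ be partitions of the same size with at most $n$ parts, let $\eta$ be a composition of $n$, and let $N\ge1$. Then $K_{N\lambda,N\mu,\eta}(q)\ne0$ if and only if $K_{\lambda\mu\eta}(q)\neq0$. In that case*
$$a(N\lambda,N\mu)=N\,a(\lambda,\mu),\qquad b(N\lambda,N\mu)=1\iff b(\lambda,\mu)=1 .$$
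*Moreover $a$ is the maximum of finitely many integral linear forms which depend only on $\eta$.*

The corresponding statements for the highest degree are proved at the same time. Nothing similar holds for intermediate degrees. For instance $K_{(2,2),(1^4)}=q^2+q^4$ has no term $q^3$, whereas $K_{(4,4),(2^4)}=q^4+q^6+q^8$.

Every Littlewood–Richardson number occurs as some $b(\lambda,\mu)$ [Kir]. Theorem 1.1 thus extends the saturation theorem of Knutson and Tao [KT] and the multiplicity one theorem of [KTW]. Saturation is also known for semi-invariants of acyclic quivers [DW] and for certain flagged coefficients [KRV]. These results do not control the exponent of $q$. The quiver behind $K_{\lambda\mu\eta}$ has a loop and relations, and the exponent is not a weight. We know of no earlier proof of the conjecture, even for $\eta=(1^n)$.

In [NY] the exponent is treated as a winding number. Every cut of the periodic diagram bounds that number from below, and a well chosen cut computes it. Our formula for the lowest degree is similar, with subspaces in place of dots. A best cut opens the loop into a chain, and on the chain the exponent becomes a weight.

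The other ingredients also have precedents. The induction used on chains adapts arguments of Schofield [S], Crawley-Boevey [CB] and Belkale [Be1, Be2] to our relations. The choice of the best cut follows the pattern of Kempf's optimal filtration [Ke]. The passage to chains is close to the reduction rules of [Re, Ro] and to the covering quivers of [W]. We prove the versions we need.

Section 2 recalls the polynomials and their geometric meaning. Cuts and their energies are introduced in §3. The main theorem and its applications are in §4, and its proof occupies §5.

## 2. Brief Review of Parabolic Kostka Polynomials

**2.1. Definition**

Fix a weakly increasing function $h:\{1,\dots,n\}\to\{0,\dots,n-1\}$ with $h(i)<i$. Define $P_\gamma(q)$ by
$$\sum_{\gamma\in\mathbb Z^n}P_\gamma(q)\,y^\gamma=\prod_{j=1}^n\ \prod_{i\le h(j)}(1-q\,y_i/y_j)^{-1}.$$
Throughout, $\lambda$ and $\mu$ are partitions of the same size with at most $n$ parts. With $\rho=(n-1,\dots,1,0)$, put
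$$K^h_{\lambda\mu}(q)=\sum_{w\in S_n}\operatorname{sgn}(w)\,P_{w(\lambda+\rho)-\mu-\rho}(q).$$

**Example 2.2.** For $h(i)=i-1$ this is $K_{\lambda\mu}(q)$. If $h(i)=\eta_1+\dots+\eta_{l-1}$ for $i$ in the $l$-th block of $\eta$, it is $K_{\lambda\mu\eta}(q)$. A general $h$ gives the Schur coefficients of the Catalan functions [BMP].

**2.3. Geometric realization**

Let $V=\mathbb C^n$ and $G=GL(V)$. Let $Y$ be the variety of pairs $(x,F)$, where $0=F_0\subset\dots\subset F_n=V$ is a complete flag and $x\in\operatorname{End}V$ satisfies
$$xF_i\subset F_{h(i)}\qquad(1\le i\le n).\tag{2.1}$$
It is a vector bundle over the flag variety. Put $L_\mu=\bigotimes_i(F_i/F_{i-1})^{-\mu_i}$.

**Theorem 2.4.** ([Br1, Br2, Ka]) *For every partition $\mu$ and every $l>0$ we have $H^l(Y,L_\mu)=0$.*

Broer proved this for $h(i)=i-1$, and for parabolic $h$ with $\mu$ constant on the blocks. The general case is due to Kato. We use it only to obtain (2.2) below.

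Let $Z$ be the variety of triples $z=(x,F,E)$, where $(x,F)\in Y$ and $V=E^0\supset\dots\supset E^n=0$ is a second complete flag. It is smooth and irreducible. Put
$$\mathcal L=L_\mu\otimes\bigotimes_j(E^{j-1}/E^j)^{\lambda_j}.$$
Let $M_D(\lambda,\mu)$ be the space of $G$-invariant sections of $\mathcal L$ on $Z$ which are homogeneous of degree $D$ in $x$.

By the Borel–Weil–Bott theorem, $K^h_{\lambda\mu}(q)$ is the graded multiplicity of $V_\lambda^*$ in the Euler characteristic of $L_\mu$ on $Y$. The second factor of $\mathcal L$ has $V_\lambda$ as its space of sections. Hence Theorem 2.4 gives
$$K^h_{\lambda\mu}(q)=\sum_D\dim M_D(\lambda,\mu)\,q^D.\tag{2.2}$$
Replacing $(\lambda,\mu)$ by $(N\lambda,N\mu)$ replaces $\mathcal L$ by $\mathcal L^N$.

**2.5. The weight of a subspace**

Set $k=\lambda_1$ and $\mu_{n+1}=0$. Let $S_1,\dots,S_m$ be the list in which each $F_i$ $(1\le i\le n)$ occurs $\mu_i-\mu_{i+1}$ times and each $E^j$ $(1\le j<n)$ occurs $\lambda_j-\lambda_{j+1}$ times. Then $S=\bigoplus_\alpha S_\alpha$ has rank $kn$, and
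$$\mathcal L=\operatorname{Hom}(\det S,\ \det V^{\oplus k}).$$
For a subspace $U\subset V$ define
$$\theta(U)=\sum_\alpha\dim(S_\alpha\cap U)-k\dim U .$$
Thus $\theta(0)=\theta(V)=0$. Since $S_\alpha\cap(U+U')$ contains $S_\alpha\cap U+S_\alpha\cap U'$, we have
$$\theta(U+U')+\theta(U\cap U')\ge\theta(U)+\theta(U').\tag{2.3}$$
A subquotient of $V$ inherits both flags, possibly with repeated terms, and hence a function $\theta$. For $U\subset U'$ one has
$$\theta(U'/U)=\theta(U')-\theta(U).\tag{2.4}$$

## 3. Cuts and Their Energies

**3.1. Winding numbers**

Consider two columns of boxes containing $(c_1,\dots,c_r)$ and $(c'_1,\dots,c'_r)$ dots, with $\sum c_i\ge\sum c_i'$. Rule 3.11 of [NY] joins each right dot to the nearest free left dot strictly above it, reading the column periodically. The local energy $H$ is the number of lines that wind.

The right dots in the first $j$ boxes must wind unless they find partners in the first $j-1$ boxes. So every $j$ gives a lower bound for $H$, and the best of these bounds is exact:
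$$H=\max_j\big(c'_1+\dots+c'_j-c_1-\dots-c_{j-1}\big).$$
This formula resembles Theorem 4.1(2) below. In (2.2), one turn around the loop corresponds to one factor of $x$.

**Definition 3.2.** Let $\varepsilon\in\{1,0,-1\}$. An *$\varepsilon$-cut* of $z=(x,F,E)$ is an increasing sequence of subspaces $(U_p)_{p\in\mathbb Z}$ such that
$$U_p=0\ \ (p\le0),\qquad U_p=V\ \ (p\gg0),\qquad xU_p\subset U_{p+\varepsilon}.$$
Its *energy* is $e(U_\bullet)=\sum_p\theta(U_p)$. It is *reduced* if $U_p\ne U_{p+1}$ whenever $p\ge0$ and $U_p\neq V$.

On $\operatorname{gr}V=\bigoplus_p U_p/U_{p-1}$, the map $x$ induces a map of degree $\varepsilon$, and $F,E$ induce complete flags of graded subspaces. These still satisfy (2.1). We call this triple $\operatorname{gr}z$.

Let $u_i$ and $v_j$ be the degrees of the lines $\operatorname{gr}F_i/\operatorname{gr}F_{i-1}$ and $\operatorname{gr}E^{j-1}/\operatorname{gr}E^j$. The pair $\tau=(u,v)$ is the *type* of the cut. Summation by parts and (2.4) give
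$$e(U_\bullet)=-\sum_p p\,\theta(\operatorname{gr}_pV)=\sum_jv_j\lambda_j-\sum_iu_i\mu_i=:e_\tau(\lambda,\mu).\tag{3.1}$$

**3.3. Generic types**

Reduced cuts have finitely many types. For such a type $\tau$, let $\widehat Z_\tau$ be the variety of pairs consisting of a point of $Z$ and an $\varepsilon$-cut of it of type $\tau$.

This variety is smooth and irreducible. Indeed, for fixed $U_\bullet$ each of $F$ and $E$ runs over one orbit of the connected stabilizer of $U_\bullet$. The admissible $x$ form a vector space whose dimension depends only on the $G$-orbit of $(U_\bullet,F)$.

Let $\mathcal T_\varepsilon$ be the set of $\tau$ for which the projection $\widehat Z_\tau\to Z$ is dominant. It depends only on $h$ and $\varepsilon$. The images of these projections are constructible. Hence there is a dense open set $Z^\circ\subset Z$ such that, for every $z\in Z^\circ$ and every $\varepsilon$, the types of the reduced $\varepsilon$-cuts of $z$ are exactly the elements of $\mathcal T_\varepsilon$.

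No $\mathcal T_\varepsilon$ is empty, since $U_p=F_p$ defines an $\varepsilon$-cut for each $\varepsilon$.

**Example 3.4.** Let $n=3$ and $h(i)=i-1$. A general $z$ has, among others, the following $1$-cuts.

| $U_1$ | $U_2$ | energy |
|---|---|---|
| $E^1$ | $V$ | $\lambda_1-\mu_1$ |
| $E^2$ | $V$ | $\mu_3-\lambda_3$ |
| $E^2$ | $E^2+xE^2$ | $\lambda_2-\lambda_3+\mu_3-\mu_1$ |
| $E^1\cap x^{-1}E^1$ | $E^1$ | $\lambda_1-\lambda_2+\mu_3-\mu_1$ |

For $\lambda=(3,1,0)$ and $\mu=(2,1,1)$ the energies are $1,1,0,1$. The $(-1)$-cut $U_p=F_p$ has energy $-2$. These values match the two ends of $K_{\lambda\mu}=q+q^2$.

As in §3.1, every cut gives a bound.

**Proposition 3.5.** *Let $s\in M_D(N\lambda,N\mu)$ and $s(z)\neq0$. For every $\varepsilon$-cut $U_\bullet$ of $z$,*
$$\varepsilon D\ge N\,e(U_\bullet).$$
*If equality holds, then $s(\operatorname{gr}z)\neq0$, where $\operatorname{gr}z$ is viewed as a point of $Z$ through any splitting of the cut.*

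Proof. Choose a splitting $U_p=\bigoplus_{p'\le p}V_{p'}$, and let $g(t)$ act on $V_p$ by $t^{-p}$. The curve
$$z(t)=\big(t^\varepsilon g(t)\,x\,g(t)^{-1},\ g(t)F,\ g(t)E\big)$$
extends to $t=0$, with $z(0)=\operatorname{gr}z$.

Take bases of the $S_\alpha$ adapted to the cut, and let $\omega\in\det S$ be their exterior product. Put $w=\sum_{\alpha,p}p\dim\operatorname{gr}_pS_\alpha$. Then $\omega(t)=t^wg(t)\omega$ extends to a generator of $\det S$ at $z(0)$. By invariance, homogeneity and (3.1),
$$s(z(t))\big(\omega(t)^N\big)=t^{\varepsilon D+Nw}\det g(t)^{kN}\,s(z)(\omega^N)=t^{\varepsilon D-Ne(U_\bullet)}\,s(z)(\omega^N).$$
The left side is regular at $t=0$, which gives both assertions. q.e.d.

## 4. Extreme Degrees in Terms of Cuts

Suppose that $K^h_{\lambda\mu}\ne0$. For $\varepsilon=\pm1$ put
$$a_\varepsilon(\lambda,\mu)=\min\{\varepsilon D\mid M_D(\lambda,\mu)\ne0\},$$
and let $b_\varepsilon(\lambda,\mu)$ be the dimension of the space $M_D(\lambda,\mu)$ at which the minimum occurs. Thus $a_1$ is the lowest degree, $-a_{-1}$ is the highest degree, and $b_{\pm1}$ are the two extreme coefficients. The main result says that the bounds of Proposition 3.5 are attained.

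**Theorem 4.1.** (1) *We have $K^h_{\lambda\mu}\neq0$ if and only if*
$$e_\tau(\lambda,\mu)\le0\quad\text{for all }\tau\in\mathcal T_0.\tag{4.1}$$
(2) *If (4.1) holds, then for $\varepsilon=\pm1$*
$$a_\varepsilon(\lambda,\mu)=\max_{\tau\in\mathcal T_\varepsilon}e_\tau(\lambda,\mu).$$
(3) *If moreover $b_\varepsilon(\lambda,\mu)=1$, then $b_\varepsilon(N\lambda,N\mu)=1$ for all $N\geq1$.*

We postpone the proof to §5 and first draw the consequences. The first one contains Theorem 1.1.

**Corollary 4.2.** *We have $K^h_{N\lambda,N\mu}\ne0$ if and only if $K^h_{\lambda\mu}\ne0$. In that case $a_\varepsilon(N\lambda,N\mu)=Na_\varepsilon(\lambda,\mu)$, and $b_\varepsilon(N\lambda,N\mu)=1$ if and only if $b_\varepsilon(\lambda,\mu)=1$.*

By [NY, Corollary 4.2], $K_{\lambda\mu}(q)=\sum_\pi q^{\mathcal E(\pi)}$. Here $\pi=\pi_1\otimes\dots\otimes\pi_l$ runs over the highest weight paths of weight $\lambda$ in $B_{\mu_1\Lambda_1}\otimes\dots\otimes B_{\mu_l\Lambda_1}$, and
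$$\mathcal E(\pi)=\sum_{j<i}H\big(\pi_j,\pi_i^{(j+1)}\big),$$
where $\pi_i^{(j+1)}$ is $\pi_i$ moved to position $j+1$ by the combinatorial $R$ matrix. A *ground state* is such a path of least energy. Let $N\pi$ be obtained by replacing every dot of $\pi$ by $N$ dots.

**Corollary 4.3.** *If $\pi$ is a ground state for $(\lambda,\mu)$, then $N\pi$ is a ground state for $(N\lambda,N\mu)$. If $\pi$ is the only ground state, then so is $N\pi$.*

Now let $\lambda$ be a partition with at most $r$ parts and size divisible by $r$. Let $B_{\ell,\lambda}(q)$ be the trace of $q^{-d}$ on the $sl_r$ highest weight vectors of weight $\lambda$ in the $\widehat{sl}_r$-module $V(\ell\Lambda_0)$, where $\ell\ge1$.

**Corollary 4.4.** *The lowest degree of $B_{N\ell,N\lambda}(q)$ is $N$ times that of $B_{\ell,\lambda}(q)$. The lowest coefficient of one series equals $1$ if and only if that of the other does.*

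**4.5. Proof of Corollary 4.2**

The forms $e_\tau$ are linear and the sets $\mathcal T_\varepsilon$ do not depend on $\lambda,\mu$. So Theorem 4.1 gives everything except the implication from $b_\varepsilon(N\lambda,N\mu)=1$ to $b_\varepsilon(\lambda,\mu)=1$.

For this, take a nonzero section $\sigma$ of extreme degree for $(\lambda,\mu)$. Multiplication by $\sigma^{N-1}$ embeds the extreme space for $(\lambda,\mu)$ into that for $(N\lambda,N\mu)$. q.e.d.

**4.6. Proof of Corollaries 4.3 and 4.4**

Highest weight paths correspond to semistandard tableaux [NY, Theorem 2.12]. Repeating each entry $N$ times preserves semistandardness, so $N\pi$ is a highest weight path.

In the pairing rule we may treat the $N$ copies of a dot one after another. They all find their partners in the box where the original dot found its partner. Hence the $R$ matrix commutes with this dilation, and $\mathcal E(N\pi)=N\mathcal E(\pi)$. Corollary 4.3 now follows from Corollary 4.2.

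For large $L$ put $\lambda^{(L)}=(\lambda_i+\ell L-|\lambda|/r)_{1\le i\le r}$. By [NY, Theorem 1.1 and §4.5], the polynomials
$$q^{-\ell rL(L-1)/2}\,K_{\lambda^{(L)},(\ell^{rL})}(q)$$
increase coefficientwise with $L$ and tend to $B_{\ell,\lambda}(q)$. They are nonzero for large $L$, since $\lambda^{(L)}$ then dominates $(\ell^{rL})$. So their lowest term is eventually that of $B_{\ell,\lambda}$.

Passing to $(N\ell,N\lambda)$ multiplies both partitions and the exponent of the prefactor by $N$. Apply Corollary 4.2 for one sufficiently large $L$. q.e.d.

## 5. Proof of Theorem 4.1

**5.1. Reduction of the statement**

Let $0\ne s\in M_D(\lambda,\mu)$, and choose $z\in Z^\circ$ with $s(z)\ne0$. Proposition 3.5 gives (4.1), and also the inequality $\geq$ in (2).

From now on we assume (4.1), fix $\varepsilon=\pm1$, and put
$$\kappa=\max_{\tau\in\mathcal T_\varepsilon}e_\tau(\lambda,\mu).$$
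It remains to show that $M_{\varepsilon\kappa}(\lambda,\mu)\neq0$ and to prove (3). We reduce both to a statement in which the loop has been opened.

**Definition 5.2.** A *chain* is a graded vector space $W=\bigoplus_{p=1}^nW_p$ of dimension at most $n$, with the following data:

- an endomorphism $x$ of degree $\varepsilon$;
- graded subspaces $0=F_0\subset\dots\subset F_n=W$ satisfying (2.1);
- graded subspaces $W=E^0\supset\dots\supset E^n=0$.

Repeated terms are allowed. The *type* of the chain records the graded dimensions of all the $F_i$ and $E^j$. A *subchain* is an $x$-stable graded subspace. Subchains and their quotients are chains with the induced data. We call $W$ *semistable* if $\theta(W)=0$ and $\theta(U)\le0$ for all subchains $U$.

The chains of type $\tau$ on a fixed graded space form a smooth irreducible variety $C_\tau$. It is a vector bundle over a product of flag varieties.

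Let $\mathcal A$ be the vector space of complex arrays $A=(A_{\beta\alpha pl})$, with $1\le\beta\le k$, $1\le\alpha\le m$, $1\le p\le n$ and $0\le l<n$. For a chain $W$ define
$$\Delta_W(A):\bigoplus_\alpha S_\alpha\longrightarrow W^{\oplus k},\qquad (\varphi_\alpha)_\alpha\longmapsto\Big(\sum_{\alpha,p,l}A_{\beta\alpha pl}\,x^l\varphi_{\alpha,p}\Big)_\beta ,$$
where $\varphi_{\alpha,p}$ is the component of $\varphi_\alpha$ of degree $p$. The dimension of the source minus that of the target is $\theta(W)$.

Suppose that $\tau$ is the type of a reduced $\varepsilon$-cut, and fix a corresponding grading of $V$. Then $C_\tau$ is a closed subvariety of $Z$, stable under $G_\tau=\prod_pGL(V_p)$. The determinant
$$\delta_A=\det\Delta(A)$$
is a $G_\tau$-invariant section of $\mathcal L$ on $C_\tau$.

**Proposition 5.3.** *Let $\tau$ be the type of a reduced $\varepsilon$-cut, and suppose that $C_\tau$ contains a semistable chain.*

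(a) *Some $\delta_A$ is nonzero.*

(b) *If the $\delta_A$ span a line $\mathbb Cf$, then every $G_\tau$-invariant section of $\mathcal L^N$ on $C_\tau$ is a multiple of $f^N$.*

**5.4. Theorem 4.1 from Proposition 5.3**

*Step 1. The best cut.* Fix $z\in Z^\circ$. A nonzero proper $x$-stable subspace $U$ gives a reduced $0$-cut of energy $\theta(U)$. Hence (4.1) shows that $\theta(U)\le0$ for all $x$-stable $U$.

Define the *length* of an $\varepsilon$-cut to be $\sum_{p\ge1}\operatorname{codim}U_p$. Suppose that $U_p=U_{p+1}\ne V$ for some $p\ge0$. This subspace is $x$-stable. Deleting one copy of it gives a shorter $\varepsilon$-cut whose energy is at least as large. It follows that $\kappa$ is the largest energy of any $\varepsilon$-cut of $z$, reduced or not.

Termwise sums and intersections of $\varepsilon$-cuts are $\varepsilon$-cuts. By (2.3), the sum of two cuts of energy $\kappa$ again has energy $\kappa$. So a shortest cut of energy $\kappa$ contains every cut of energy $\kappa$. It is therefore unique, and it is reduced. We call it the *best cut* of $z$.

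For the best cut, $\operatorname{gr}z$ is semistable. To see this, let $\bar U$ be a subchain, and let $U'_p\subset U_p$ be the preimage of $\bar U_p$. Then $U'_\bullet$ is an $\varepsilon$-cut. By (2.4),
$$\kappa\ge e(U'_\bullet)=\sum_p\big(\theta(U_{p-1})+\theta(\bar U_p)\big)=\kappa+\theta(\bar U).$$

*Step 2. A rational section.* Energy and length depend only on the type. Choose $\tau\in\mathcal T_\varepsilon$ of energy $\kappa$, and of least length among such types. Every $z\in Z^\circ$ has a cut of type $\tau$, and any such cut is the best one. So $\widehat Z_\tau\to Z$ is bijective over $Z^\circ$. Since we are in characteristic zero, it is birational. By Step 1, Proposition 5.3 applies to $\tau$.

On $\widehat Z_\tau$ the spaces $S_\alpha\cap U_p$ form vector bundles. There are canonical isomorphisms $\det\operatorname{gr}S_\alpha\cong\det S_\alpha$ and $\det\operatorname{gr}V\cong\det V$. Therefore
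$$\widehat\sigma_A(z,U_\bullet)=\det\Delta_{\operatorname{gr}z}(A)$$
is a $G$-invariant section of the pullback of $\mathcal L$. By birationality it defines an invariant rational section $\sigma_A$ of $\mathcal L$ on $Z$.

A point of $C_\tau$, with the cut $U_p=\bigoplus_{p'\le p}V_{p'}$, is a point of $\widehat Z_\tau$. At such points
$$\widehat\sigma_A=\delta_A.\tag{5.1}$$
By Proposition 5.3(a) and the irreducibility of $\widehat Z_\tau$, some $\sigma_A$ is nonzero.

Now replace $x$ by $tx$. The cut remains a cut. The map $\Delta_{\operatorname{gr}z}(A)$ is conjugated by the operator which acts as $t^{\varepsilon p}$ in degree $p$. By (3.1), its determinant is multiplied by
$$t^{-\varepsilon\sum_pp\,\theta(\operatorname{gr}_pV)}=t^{\varepsilon\kappa}.$$
Thus $\sigma_A$ is homogeneous of degree $\varepsilon\kappa$ in $x$.

*Step 3. Absence of poles.* Let $\mathcal O$ be the local ring of a prime divisor of $Z$. It is a discrete valuation ring with fraction field $\mathbb K=\mathbb C(Z)$. Over $\mathcal O$ we have an endomorphism $x$ of $\mathcal O^n$ and direct summands $S_\alpha\subset\mathcal O^n$. By birationality we also have a cut of $\mathbb K^n$ of type $\tau$.

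Intersect the terms of this cut with $\mathcal O^n$. The resulting submodules $U_p$ satisfy $xU_p\subset U_{p+\varepsilon}$, and each $U_p/U_{p-1}$ is torsion-free, hence free. The module $(S_\alpha\cap U_p)/(S_\alpha\cap U_{p-1})$ embeds in $U_p/U_{p-1}$, so it is free too. Consequently the canonical isomorphisms of determinants in Step 2 hold over $\mathcal O$.

The formula for $\Delta(A)$ now defines an $\mathcal O$-linear map
$$\bigoplus_\alpha\operatorname{gr}S_\alpha\longrightarrow(\operatorname{gr}\mathcal O^n)^{\oplus k}$$
between free modules of equal rank. Its determinant is $\sigma_A$. So $\sigma_A$ has no pole along the divisor.

Since $Z$ is smooth, $\sigma_A\in M_{\varepsilon\kappa}(\lambda,\mu)$. This proves (1) and (2).

*Step 4. The extreme coefficient.* The pullback of $\sigma_A$ equals $\widehat\sigma_A$ on all of $\widehat Z_\tau$. By (5.1), $\sigma_A$ restricts to $\delta_A$ on $C_\tau$. If $b_\varepsilon(\lambda,\mu)=1$, the $\delta_A$ therefore span a line.

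Let $0\ne s\in M_{\varepsilon N\kappa}(N\lambda,N\mu)$, and take $z\in Z^\circ$ with $s(z)\ne0$. For the best cut of $z$, equality holds in Proposition 3.5. Hence $s$ is nonzero at $\operatorname{gr}z$, which is $G$-conjugate to a point of $C_\tau$.

So restriction to $C_\tau$ is injective on $M_{\varepsilon N\kappa}(N\lambda,N\mu)$. By Proposition 5.3(b) this space has dimension at most one, and by (2) it is nonzero. This proves (3). q.e.d.

**5.5. Proof of Proposition 5.3**

For $\varphi\in\ker\Delta_W(A)$, let $I(\varphi)$ be the span of all the vectors $x^l\varphi_{\alpha,p}$. Since $x^n=0$, it is a subchain. It contains every $\varphi_\alpha$.

**Lemma 5.6.** *Suppose that the rank of $\Delta_W(A)$ is maximal as $A$ varies in $\mathcal A$. Let $\varphi\in\ker\Delta_W(A)$ and $I=I(\varphi)$. Then*
$$\operatorname{coker}\Delta_W(A)\cong\operatorname{coker}\Delta_{W/I}(A).$$

Proof. Choose $\psi_1,\dots,\psi_c$ whose images under $\Delta_W(A)$ form a basis of its image. Suppose that $\Delta_W(A')\varphi$ lies outside this image for some $A'$. For small $t\ne0$ the vectors
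$$\Delta_W(A+tA')\psi_i\quad(1\le i\le c),\qquad t^{-1}\Delta_W(A+tA')\varphi=\Delta_W(A')\varphi$$
are then independent. This contradicts maximality.

Letting $A'$ run over the coordinate vectors of $\mathcal A$, we find that the image of $\Delta_W(A)$ contains $I^{\oplus k}$. The source of $\Delta_W(A)$ maps onto the source of $\Delta_{W/I}(A)$, compatibly with the two maps. The lemma follows. q.e.d.

The next lemma deals with the relations (2.1). It shows that a quotient can be deformed freely while the subchain stays fixed.

**Lemma 5.7.** *Let $W\in C_\tau$, let $I$ be a subchain, and let $\bar\tau$ be the type of $W/I$. There is a family $(W_t)_{t\in T}$ in $C_\tau$, with $T$ irreducible, such that:*

1. *$W$ belongs to the family;*
2. *$I$ is a subchain of every $W_t$, with the same induced data;*
3. *the quotients $W_t/I$ run over all chains of type $\bar\tau$, up to isomorphism.*

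Proof. Choose a graded complement $J$ of $I$ such that $F_i=(F_i\cap I)\oplus(F_i\cap J)$ for all $i$. Choose a graded complement $J'$ with the same property for $E$. Identify both with $W/I$. With respect to $I\oplus J$ the map $x$ is block triangular, and each of its blocks satisfies (2.1) separately.

Let $T$ consist of the pairs $t=(\xi,g)$ of the following kind. The map $\xi$ is an endomorphism of $W/I$ of degree $\varepsilon$ satisfying (2.1), and $g$ is a graded automorphism of $W/I$.

To form $W_t$, keep $F$ and replace the block $J\to J$ of $x$ by $\xi$. Replace $E$ by its image under $1\oplus g$, acting on $I\oplus J'$. Properties 1 and 2 are clear. Property 3 holds because graded automorphisms act transitively on graded flags of a given type. q.e.d.

For a closed irreducible $X\subset C_\tau$, let $c(X)$ be the minimum of $\dim\operatorname{coker}\Delta_W(A)$ on $X\times\mathcal A$. Write $c(\tau)=c(C_\tau)$.

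The minimum is attained on a dense open subset of $X\times\mathcal A$, and there are only finitely many types. Hence a general $A$ has the following property: it attains $c(X)$ on a dense open subset of $X$, and it attains $c(\tau')$ on a dense open subset of every $C_{\tau'}$.

**Lemma 5.8.** *Let $A$ be general, and let $W\in X$ satisfy $\dim\operatorname{coker}\Delta_W(A)=c(X)$. Let $\varphi\in\ker\Delta_W(A)$ and $I=I(\varphi)$, and form the family of Lemma 5.7. Then $\varphi\in\ker\Delta_{W_t}(A)$ for all $t$. If the family lies in $X$, then $c(X)=c(\bar\tau)$.*

Proof. By property 2 of Lemma 5.7, $\varphi$ lies in the kernel for every $t$, and it always generates the same subchain $I$.

Suppose that the family lies in $X$. Consider the two conditions
$$\dim\operatorname{coker}\Delta_{W_t}(A)=c(X),\qquad \dim\operatorname{coker}\Delta_{W_t/I}(A)=c(\bar\tau).$$
Both are open in $t$. The first is satisfied for some $t$ by property 1, and the second by property 3. As $T$ is irreducible, some $t$ satisfies both. The first condition implies that $\Delta_{W_t}(A)$ has maximal rank as $A$ varies. Now apply Lemma 5.6 to $W_t$. q.e.d.

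**Lemma 5.9.** *Every chain $W$ of type $\tau$ has a subchain $U$ with $\theta(U)-\theta(W)\ge c(\tau)$.*

Proof. We use induction on $\dim W$. The function $\theta$ is upper semicontinuous on Grassmannians, and these are projective. So the chains having the stated property form a closed subset of $C_\tau$. It therefore suffices to fix a general $A$ and to treat those $W$ at which $c(\tau)$ is attained.

If $\Delta_W(A)$ is injective, then $c(\tau)=-\theta(W)$ and we take $U=0$.

Otherwise choose $\varphi\ne0$ in the kernel and put $I=I(\varphi)\ne0$. Lemma 5.8 with $X=C_\tau$ gives $c(\tau)=c(\bar\tau)$. By induction $W/I$ has a subchain $U/I$ with
$$\theta(U/I)-\theta(W/I)\ge c(\bar\tau).$$
By (2.4), the left side equals $\theta(U)-\theta(W)$. q.e.d.

We can now prove (a). Lemma 5.9, applied to a semistable chain, gives $c(\tau)=0$. So $\Delta_W(A)$ is surjective for some $W$ and $A$. Its source and target have the same dimension, hence $\delta_A\ne0$.

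For (b), let $X$ be an irreducible component of the divisor $\{f=0\}$. All the $\delta_A$ vanish on $X$, so $c(X)\ge1$. Take a general $A$, for which $\delta_A$ is a nonzero multiple of $f$. Take a general $W\in X$, so that it attains $c(X)$ and lies on no other component. Choose $0\ne\varphi\in\ker\Delta_W(A)$ and put $I=I(\varphi)$.

By Lemma 5.8, $\delta_A$ vanishes on the whole family $(W_t)$. The family is irreducible and passes through $W$, so it lies in $X$. Therefore $c(\bar\tau)=c(X)\ge1$. Lemma 5.9 for $W/I$, together with (2.4), yields a subchain $U\subset W$ with $\theta(U)\ge1$.

Apply the computation in Proposition 3.5 to the $0$-cut $0\subset U\subset V$, using a graded complement of $U$. Then $g(t)\in G_\tau$, and the curve stays in $C_\tau$. We conclude:

$(*)$ Every $G_\tau$-invariant section of a positive power of $\mathcal L$ on $C_\tau$ vanishes on $X$.

Let $s\ne0$ be an invariant section of $\mathcal L^N$ on $C_\tau$, and suppose that $s/f^N$ has a pole. Write the minimum of $\operatorname{ord}_Xs/\operatorname{ord}_Xf$ over the components $X$ as $y/y'$, with integers $y\ge0$ and $y'>0$. Then $y<Ny'$. The quotient $s^{y'}/f^y$ is a regular invariant section of $\mathcal L^{Ny'-y}$. It does not vanish identically on a component where the minimum occurs. This contradicts $(*)$.

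So $s/f^N$ is a regular invariant function on $C_\tau$. The element of $G_\tau$ acting by $t^{\varepsilon p}$ on $V_p$ fixes both flags and multiplies $x$ by $t$. Hence the function does not depend on $x$. It is then a regular function on a product of flag varieties, and so it is constant. This proves (b). q.e.d.

## 6. Summary and Discussion

We have expressed the two extreme degrees of $K^h_{\lambda\mu}(q)$ as energies of best cuts. Since these energies are linear in $(\lambda,\mu)$, Kirillov's saturation conjecture follows. The same method gives the multiplicity one property of the extreme coefficients.

The assumption that $\mu$ is a partition cannot be dropped. For $n=2$ and $h(2)=1$, the defining sum equals $q-1$ at $\lambda=(1,1)$, $\mu=(0,2)$. It equals $q^2-q$ at the doubled weights.

The sets $\mathcal T_\varepsilon$ are finite, but we have defined them geometrically. We do not know a description in terms of paths, nor a procedure that builds a ground state from a best cut.

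Energy formulas for $q$-weight multiplicities of other classical types are given in [CKL, GILL]. Our determinants are special to $GL_n$, and the present argument says nothing about the lowest degrees in those types.
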